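\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\S{\mathcal{S}}
\def\H{\mathcal{H}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\U{\mathcal{U}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\ls{\lesssim}
\def\loc{{\rm loc}}

\title{\bf The exact range of well-posedness for dissipative Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\, We consider the equations
$u_t+\H u_{xx}+|D|^\alpha u+uu_x=0$ on the line, $0\le\alpha\le2$.
For every $\alpha$ and every $s>-1/2$ we prove global well-posedness in
$H^s(\R)$, as well as the inviscid limit. The flow map is smooth when
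$\alpha\ge1$. In particular the index $-\alpha/4$, obtained by Vento for
$1<\alpha<2$, is not optimal. Norm inflation occurs for $s<-1/2$, and for
$s=-1/2$ if $\alpha<2$. The remaining case $(\alpha,s)=(2,-1/2)$ is well-posed.

\section{Introduction, main results and notations}
\subsection{Introduction}
This paper is concerned with real-valued solutions of
\begin{equation}\label{dBO}\tag{dBO}
\left\{\begin{array}{l}u_t+\H u_{xx}+\nu|D|^\alpha u+uu_x=0,\quad t>0,\ x\in\R,\\
u(0,\cdot)=u_0\in H^s(\R),\end{array}\right.
\end{equation}
where $0\le\alpha\le2$ and $0\le\nu\le1$. The operators $\H$ and $|D|^\alpha$
have symbols $-i\,{\rm sgn}\,\xi$ and $|\xi|^\alpha$, with $|D|^0=1$.

\medskip
For $\nu=0$ this is the Benjamin-Ono equation \cite{Ben,Ono}. Its flow map
is not $\C^2$ on any $H^s(\R)$ \cite{MST}. Tao \cite{Tao} solved it in
$H^1(\R)$ by means of a gauge transform, and Ionescu and Kenig \cite{IK}
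reached $L^2(\R)$. The full subcritical range $s>-1/2$ was obtained from
complete integrability, by G\'erard, Kappeler and Topalov \cite{GKT} on the
circle and by Killip, Laurens and Vi\c san \cite{KLV} on the line and the
circle. Gassot and Laurens \cite{GL} extended the periodic result to
perturbations of order zero, using Birkhoff coordinates.

\medskip
For $\alpha=2$ and $\nu>0$ we get the Benjamin-Ono-Burgers equation
\cite{ER}, which Otani \cite{Ot} solved in $H^s(\R)$, $s>-1/2$. Its limit
$\nu\to0$ was studied in $H^{1/2}(\R)$ by Molinet \cite{Mo}, and for small
$L^2$ data with a low frequency condition by Chen, Guo and Han \cite{CGH}.

\medskip
For general $\alpha$ and $\nu=1$, the reference result is due to Vento
\cite{V}: if $1<\alpha\le2$ and $s>-\alpha/4$, then (\ref{dBO}) is globally
well-posed in $H^s(\R)$ with a smooth flow map. He also showed that the flow
map is never $\C^2$ when $\alpha<1$. For all $0\le\alpha\le2$, Molinet and
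Vento \cite{MV} proved local well-posedness and the inviscid limit for
$s\ge1/2$. We know of no result going below these indices. We show here that
the threshold is $-1/2$, whatever the order of the dissipation.

\medskip
The proof combines Tao's gauge with the Lax operator $L_u$. Let $C_\pm$ be
the projections on positive and negative frequencies and let $F_x=u$. Our
unknowns are $Z=e^{iF}h(L_u)C_+u$, where $h$ is a dyadic cutoff. For $\nu=0$,
and after normalizing the nonlinearity, they solve
$$(\partial_t-i\partial_x^2)Z=2e^{iF}\partial_xC_-(\overline YZ),
\qquad Y=e^{iF}C_+u.$$
At positive frequencies only the positive frequencies of $e^{iF}$
contribute, so the right-hand side is in effect cubic. Half of the derivative
is absorbed by $\overline YZ$, thanks to an estimate of Ozawa-Tsutsumi type
\cite{OT}. The other half is absorbed by the product of $e^{iF}$ with a test
function. As for the dissipation, it is an average of translations, and $Z$
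depends on $u$ in a way that commutes with translations. Hence it passes
through the change of unknown, up to an error which is integrable in time.

Several ingredients are borrowed. The form of the Lax pair, and the idea of
applying a function of $L_u$ to $C_+u$ as a gauge, come from \cite{KLV}.
Ozawa-Tsutsumi estimates for perturbed flows were used by Hadama \cite{Ha}
for nonlocal Schr\"odinger equations; ours is derived from the interaction
identity of Planchon and Vega \cite{PV}. Comparing solutions which have the
same low frequencies follows \cite{IK}.

\medskip
In the opposite direction, we prove norm inflation. For $s<-1/2$ we pass to
a zero dispersion limit, as Hur \cite{Hur} did for other equations. For
$s=-1/2$ we use data which are small but whose Lax operator has a negative
eigenvalue. This idea is from \cite{GKT}.

\subsection{Main results}
Smooth solutions are those in $\C([0,T];H^\infty(\R))$.

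\begin{theorem}\label{main}
Let $0\le\alpha\le2$, $s>-1/2$ and $T>0$. Smooth solutions of (\ref{dBO})
are global, and the map $(u_0,\nu)\mapsto u$ has a unique continuous extension
$$H^s(\R)\times[0,1]\longrightarrow\C([0,T];H^s(\R)).$$
The function $u$ is locally square integrable and solves (\ref{dBO}) in the
sense of distributions. Moreover:
\begin{enumerate}
\item If $\alpha>0$ and $\nu>0$, then $u\in\C((0,T];H^\infty(\R))$, and $u$ is
the only solution in $\C([0,T];H^s(\R))\cap\C((0,T];H^\infty(\R))$.
\item If $\alpha\ge1$ and $\nu>0$, then $u_0\mapsto u$ is of class $\C^\infty$
from $H^s(\R)$ to $\C([0,T];H^s(\R))$.
\end{enumerate}
\end{theorem}

Continuity at $\nu=0$ is the inviscid limit. By \cite[Theorem 1.3]{V}, the
condition $\alpha\ge1$ in the last statement is necessary. The case
$\alpha=1$ was left open in \cite{V}.

\begin{remark}
For $1\le\alpha<2$ and $-1/2<s<-\alpha/4$, Theorem \ref{main} contradicts
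\cite[Theorem 1.2]{V}, according to which the flow map is not $\C^3$.
The proof given there overlooks a cancellation. In the notation of
\cite[Section 5.2]{V}, an integral over $K^1_\xi\cup K^2_\xi\cup K^3_\xi$ is
bounded from below using only the modulus of $\xi_2/\chi(\xi_2,\xi_1)$.
These three sets have the same measure. Outside a subset of vanishing
relative measure, the quotient is asymptotic to $i/N$ on the first and to
$-i/(2N)$ on the other two. The leading terms therefore add up to zero.
\end{remark}

\begin{remark}
When $\alpha=0$ or $\nu=0$, we only claim uniqueness of the continuous
extension. For $\nu=0$ we recover the theorem of \cite{KLV} on the line,
which is not used in the proof.
\end{remark}

The next result shows that the range of $s$ cannot be enlarged when $\alpha<2$.

\begin{theorem}\label{ill}
Let $\nu=1$. Assume that $0\le\alpha\le2$ and $s<-1/2$, or that
$0\le\alpha<2$ and $s=-1/2$. Then there are smooth solutions $u_n$ and
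positive times $t_n\to0$ such that
$$\|u_n(0)\|_{H^s}\to0,\qquad\|u_n(t_n)\|_{H^s}\to\infty.$$
\end{theorem}

\begin{remark}
The case $s=-1/2$ of Theorem \ref{ill}, and only this case, relies on the
soliton resolution theorem in the preprint \cite{GGM}. With Theorem
\ref{endpoint} below, we conclude that for $\nu=1$ the problem is well-posed
in $H^s(\R)$ if and only if $s>-1/2$ or $(\alpha,s)=(2,-1/2)$.
\end{remark}

Section \ref{sec-lin} contains the linear estimates. In Section
\ref{sec-bil} we perform the gauge transform and estimate the nonlinear
term. Theorems \ref{main} and \ref{ill} are proved in Sections
\ref{sec-main} and \ref{sec-ill}. The Appendix treats $(\alpha,s)=(2,-1/2)$.

\subsection{Notations}
Unless otherwise stated, implicit constants do not depend on $\nu$. We write
$$D=-i\partial_x,\quad f'=\partial_xf,\quad f_\pm=C_\pm f,\quad
\tau_yf=f(\cdot+y),\quad\Delta_y=\tau_y-1.$$
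The letters $\ka,\mu,J,K,N$ denote dyadic numbers $\ge1$. Fix an even cutoff
$\chi_1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $N\ge2$ put
$\chi_N=\chi_1(\cdot/N)-\chi_1(2\,\cdot/N)$, and let $P_N=\chi_N(D)$. We denote
by $\tilde P_N$ a slightly wider projection. Let $I_1=[-2,2]$,
$I_N=[N/2,2N]$ for $N\ge2$, $\chi_N^+=\chi_N{\bf 1}_{I_N}$ and
$P_N^+=\chi_N^+(D)$.

Space-time norms are taken on $[0,T]\times\R$, with the time variable first.
The spatial $L^p$ norm is $\|\cdot\|_p$, and $L^2$ means $L^2L^2$. We set
$$\|u\|_{E^s}=\|u\|_{L^\infty H^s}+\nu^{1/2}\|u\|_{L^2H^{s+\alpha/2}},\qquad
\|u\|_\loc=\sup_{x_0}\|u\|_{L^2([0,T]\times[x_0,x_0+1])}.$$

Replacing $u$ by $2u$, we work from now on with
\begin{equation}\label{eq}
u_t=\mathcal B(u)-\nu|D|^\alpha u,\qquad\mathcal B(u)=-\H u_{xx}-(u^2)_x,
\end{equation}
and we denote the linear semigroup by $S_\alpha(t)$. The classical energy
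method (see \cite{Io}; the dissipative term has the good sign) gives a unique
maximal smooth solution for $u_0\in H^\infty$. It persists as long as its
$H^2$ norm is bounded, it depends smoothly on parameters in the data, and
its $L^2$ norm does not increase. Two solutions with coefficients
$\nu,\tilde\nu$ satisfy
\begin{equation}\label{stab}
\tfrac d{dt}\|u-\tilde u\|_2\le C\|\tilde u'\|_\infty\|u-\tilde u\|_2
+|\nu-\tilde\nu|\,\|\tilde u\|_{H^2}.
\end{equation}

For $0<\alpha<2$ we have, in the principal value sense,
\begin{equation}\label{levy}
|D|^\alpha f=-\int\Delta_yf\,d\m(y),\qquad d\m=c_\alpha|y|^{-1-\alpha}dy.
\end{equation}
For $\alpha=2$, integrals against $\m$ stand for limits, as $y_0\to0$, of
integrals against $y_0^{-2}(\delta_{y_0}+\delta_{-y_0})$. For $\alpha=0$ we put
$\m=0$. Let $A=-\int_{|y|\le1}\Delta_y\,d\m$ and $B=|D|^\alpha-A$. In all cases
$B$ is the convolution with a finite measure, and
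\begin{equation}\label{A}
\int_{|y|\le1}\|\Delta_yf\|_2^2\,d\m=2\|A^{1/2}f\|_2^2,\qquad
1+A\sim\langle D\rangle^\alpha.
\end{equation}

Until the end of Section \ref{sec-apriori} we fix integers $k,m\ge0$, on
which constants may depend, and we assume
$$-1/2<s<0,\qquad\eps=s+1/2,\qquad\theta=\eps/2.$$
We also assume $T\le1$, except in Proposition \ref{global}.

\section{Linear estimates}\label{sec-lin}
\subsection{Multipliers and the Lax operator}
Since $s>-1/2$, we have $H^{s+1}\cdot H^s\subset H^s$. Splitting
$f=P_1f+P_{>1}f$ and using Bernstein's inequality, we obtain
\begin{gather}
\|P_{>1}f\|_\infty\ls\|f'\|_{H^s},\qquad
\|fg\|_{H^s}\ls(\|f\|_\infty+\|f'\|_{H^s})\|g\|_{H^s},\label{mult1}\\
\|P_\mu(fP_Kg)\|_2\ls(\|f\|_\infty+\|f'\|_{H^s})
\min\Big(\frac\mu K,\frac K\mu\Big)^{1/2+\eps}\|P_Kg\|_2.\label{mult2}
\end{gather}

For real $u\in H^\infty$, define on $L^2_+=C_+L^2$
$$T_uf=C_+(uf),\qquad L=L_u=D+T_u,\qquad
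\mathcal Pf=if''-2C_+(uf'+u_-'f).$$
The operator $L$ is self-adjoint and $\mathcal P$ is antisymmetric. We use the
Lax identities of \cite{KLV}, written for $q(t)=-u(-t)$ in that paper:
\begin{equation}\label{lax}
T_{\mathcal B(u)}=[\mathcal P,L],\qquad C_+\mathcal B(u)=\mathcal Pu_+.
\end{equation}

Let $\S_\ka$ be the set of smooth complex functions $h$ supported in $I_\ka$
such that $|h^{(j)}|\le\ka^{-j}$ for $j\le k+m+10$. For $h\in\S_\ka$ we put
$$\psi_h(u)=h(L_u)u_+\in H^\infty,\qquad R_h(u)=\psi_h(u)-h(D)u_+.$$
The function $\chi_\ka^+$ is a bounded multiple of an element of $\S_\ka$. For
this choice of $h$ we write $\psi_\ka$, $R_\ka$, and so on.

\begin{lemma}\label{calc}
There is $\delta>0$ such that, if $\|u\|_{H^s}\le\delta$, then $L_u>-1$, and
for $h\in\S_\ka$ and $0\le j\le k+m+2$,
\begin{equation}\label{R}
\|d^jR_h(u)[v_1,\dots,v_j]\|_2\ls\ka^{-s-\eps}\|u\|_{H^s}^{\max(2-j,0)}
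\prod_{l=1}^j\|v_l\|_{H^s}.
\end{equation}
Furthermore $u_+=\sum_\ka\psi_\ka(u)$ and
$d\psi_h(u)[\mathcal B(u)]=\mathcal P\psi_h(u)$.
\end{lemma}

\begin{proof}
For real $\ka\ge1$ let $\|f\|_{H^\gamma_\ka}=\|(1+|D|/\ka)^\gamma f\|_2$. Then
$\|v\|_{H^s_\ka}\le\ka^{-s}\|v\|_{H^s}$. Rescaling the product law, we get
$$\|T_v\|_{H^{s+1}_\ka\to H^s_\ka}\ls\ka^{1/2}\|v\|_{H^s_\ka}
\le\ka^{1-\eps}\|v\|_{H^s}.$$
By a Neumann series, $\Gamma=(L+\ka)^{-1}$ exists and maps $H^s_\ka$ to
$H^{s+1}_\ka$ with norm $O(\ka^{-1})$. In particular $L>-1$, which gives
$u_+=\sum\psi_\ka$. From
$$(L-\zeta)^{-1}=\Gamma+(\zeta+\ka)\Gamma^2+(\zeta+\ka)^2\Gamma(L-\zeta)^{-1}\Gamma$$
and self-adjointness, we see that $(L-\zeta)^{-1}$ maps $H^s_\ka$ to
$H^{s+1}_\ka$ with norm $O(|{\rm Im}\,\zeta|^{-1})$ when $|\zeta|\ls\ka$.

The Helffer-Sj\"ostrand formula \cite[Section 2.2]{Da} reads
$$h(L)=\frac1\pi\int\bar\partial\tilde h(\zeta)(L-\zeta)^{-1}d^2\zeta,$$
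where $\tilde h$ is supported in $|\zeta|\ls\ka$ and
$|\bar\partial\tilde h|\ls\ka^{-1}(|{\rm Im}\,\zeta|/\ka)^{k+m+8}$. Therefore
$$R_h=-\frac1\pi\int\bar\partial\tilde h(\zeta)\,
(L-\zeta)^{-1}T_u(D-\zeta)^{-1}u_+\,d^2\zeta.$$
This gives (\ref{R}) for $j=0$. A derivative in the direction $v$ either
replaces one of the two explicit factors $u$ by $v$, or inserts
$-T_v(L-\zeta)^{-1}$. The latter costs at most
$C\ka^{1-\eps}|{\rm Im}\,\zeta|^{-1}\|v\|_{H^s}$, so (\ref{R}) follows for all $j$.
Finally, by (\ref{lax}) the derivative of $(L-\zeta)^{-1}$ in the direction
$\mathcal B(u)$ is $[\mathcal P,(L-\zeta)^{-1}]$. This proves the last identity.
\end{proof}

Put $|v|_\ka=\ka^s\|\tilde P_\ka v\|_2+\ka^{-\eps}\|v\|_{H^s}$, so that
$\sum_\ka|v|_\ka^2\sim\|v\|_{H^s}^2$. Since $\psi_h(\tau_yu)=\tau_y\psi_h(u)$,
Lemma \ref{calc} implies
\begin{equation}\label{psi}
\|\psi_h\|_2\ls\ka^{-s}|u|_\ka,\quad\|d\psi_h[v]\|_2\ls\ka^{-s}|v|_\ka,\quad
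\|\Delta_y\psi_h\|_2\ls\ka^{-s}|\Delta_yu|_\ka.
\end{equation}

\subsection{Schr\"odinger equation with a slowly varying potential}\label{sec-V}
The damping of the low frequencies will produce a smooth real potential
$V(t,x)$, possibly unbounded, such that $|V'|\le1$ and the spatial Fourier
transform of $V$ is supported in $[-2,2]$. Let
$\L=\partial_t-i\partial_x^2-iV$. Conjugation by $\exp(i\int_0^tV)$ turns $\L$
into a magnetic Schr\"odinger operator with smooth bounded coefficients.
Hence $\L$ has a unitary propagator $\U(t,t')$, which preserves $H^\infty$.
Write $\U(t)=\U(t,0)$. For $|b|<1/2$ we define the Bourgain-type norm
$$\|z\|_{X^b}=\|{\bf 1}_{[0,T]}\,\U(t)^{-1}z\|_{H^b(\R;L^2)}.$$
Sharp time cutoffs are bounded on these spaces, and $X^{-b}$ is dual to $X^b$.

Let $q$ be a bump function adapted to an interval of length $\gtrsim1$. Its
kernel $\check q$ satisfies $\|x\check q\|_1\ls1$, so $[q(D),V]$ is bounded on
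$L^2$. Thus $\U^{-1}q(D)\U$ is Lipschitz in time, and $q(D)$ is bounded on
$X^b$, uniformly in $q$.

\begin{lemma}\label{lin}
Let $0<b<1/2$, $\Lambda\ge1$ and $\L z=f+g$. Then
$$\|z\|_{X^b}\ls\|z\|_{L^\infty L^2}+\Lambda^{1/2}\|z\|_{L^2}
+\|f\|_{X^{-b}+L^1L^2}+\Lambda^{-1/2}\|g\|_{L^2}.$$
\end{lemma}

\begin{proof}
Let $y={\bf 1}_{[0,T]}\U^{-1}z$, and let $\tau$ be the time frequency. The
region $|\tau|\le\Lambda$ is controlled by $\Lambda^{1/2}\|z\|_{L^2}$. For
$|\tau|>\Lambda$ we use
$$\partial_ty={\bf 1}_{[0,T]}\U^{-1}(f+g)+y(0)\delta_0-y(T)\delta_T.$$
In this region $|\tau|^{b-1}$ is square integrable, and it is bounded by
$|\tau|^{-b}$ and by $\Lambda^{-1/2}$.
\end{proof}

\section{Bilinear estimates}\label{sec-bil}
\subsection{Dyadic blocks estimate}
\begin{proposition}\label{OT}
There is $b\in(0,1/2)$, depending only on $\theta$, such that for all $K$,
\begin{equation}\label{bil}
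\|P_K(f\bar g)\|_{L^2}\ls K^{-1/2+\theta}\|f\|_{X^b}\|g\|_{X^b}.
\end{equation}
\end{proposition}

\begin{proof}
Let first $f,g$ be $H^\infty$ solutions of $\L f=\L g=0$. Put $\rho_f=|f|^2$ and
$j_f=2\,{\rm Im}(\bar ff')$. Then
$$\partial_t\rho_f=-j_f',\qquad
\partial_tj_f=-(4|f'|^2-\rho_f'')'+2V'\rho_f.$$
Consequently
$I=\iint_{x>y}\big(j_f(x)\rho_g(y)-\rho_f(x)j_g(y)\big)dxdy$ satisfies
$$\frac{dI}{dt}=4\|(f\bar g)'\|_2^2
+2\iint_{x>y}(V'(x)-V'(y))\rho_f(x)\rho_g(y)\,dxdy.$$
For any $\xi_0$, replacing $j$ by $j-2\xi_0\rho$ does not change $I$. Also
$\|j_f-2\xi_0\rho_f\|_1\le2\|f\|_2\|(D-\xi_0)f\|_2$, and
$|\frac d{dt}\|(D-\xi_0)f\|_2|\le\|f\|_2$. Suppose that $f$ at some time, and
$g$ at some time, have frequencies within $O(K)$ of $\xi_0$. Then
\begin{equation}\label{box}
\|(f\bar g)'\|_{L^2}\ls K^{1/2}\|f\|_2\|g\|_2.
\end{equation}

For general solutions $f,g$, take a smooth partition of unity $(Q_n)$ in
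frequency, adapted to intervals of length $K$. We have
$$Q_nf(t)=\U(t)Q_nf(0)+i\int_0^t\U(t,t')[Q_n,V]f(t')\,dt'.$$
By the assumptions on $V$, the function $[Q_n,V]f$ has frequencies within
$O(1)$ of the support of $Q_n$, and $\sum_n\|[Q_n,V]f\|_2^2\ls\|f\|_2^2$.
Only pairs with $|n-n'|\ls1$ contribute to
$P_K(Q_nf\,\overline{Q_{n'}g})$. By (\ref{box}) and the inequalities of
Minkowski and Cauchy-Schwarz, we obtain for $K\ge2$
$$\|P_K(f\bar g)\|_{L^2}\ls K^{-1/2}\|f\|_2\|g\|_2.$$
For $K=1$ this follows from Bernstein's inequality.

Now consider $(a_1,a_2)\mapsto P_K(\U a_1\overline{\U a_2})$, with values in
$L^2$. By Fourier inversion in time, its norm on $H^{b_1}(\R;L^2)^2$ is
$O(K^{-1/2})$ for each $b_1>1/2$. By Bernstein's inequality and
$H^{1/4}(\R)\subset L^4(\R)$, its norm on $H^{1/4}(\R;L^2)^2$ is $O(K^{1/2})$.
Interpolation gives (\ref{bil}) with $b=(1-\theta)b_1+\theta/4$, which is less
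than $1/2$ if $b_1$ is close to $1/2$.
\end{proof}

We fix this $b$ and write $X=X^b$ and $X_*=X^{-b}+L^1L^2$.

\subsection{The gauge transform}\label{sec-gauge}
We shall estimate a solution and its derivatives with respect to the data
at the same time. Let $u_0$ depend smoothly on a parameter $r=(r_1,r_2)$ near
$0$, with values in $H^\infty$. Let $u$ be the corresponding solution on
$[0,T]$. The superscript $\circ$ denotes the value at $r=0$. We assume that
$$u_0-u_0^\circ=\beta_0+G_0',$$
where $\beta_0,G_0$ are real, are smooth in $r$ with values in $H^\infty$, and
vanish at $r=0$. We require one of the following:
\begin{enumerate}
\item[(I)] $\beta_0=0$;
\item[(II)] $\alpha\ge1$, $\nu>0$, and $\widehat{\beta_0}$ is supported in $[-2,2]$.
\end{enumerate}
Then $u-u^\circ=\beta+G'$, where $\beta=S_\alpha(t)\beta_0$ and
\begin{equation}\label{G}
G_t+\H G_{xx}+\nu|D|^\alpha G=(u^\circ)^2-u^2,\qquad G|_{t=0}=G_0.
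\end{equation}

\medskip\noindent{\bf Convention.} Until the end of Section
\ref{sec-apriori}, any norm $\|f\|$ of a function depending on $r$ means
$$\sum_{j\le k,\ l\le m}\frac1{j!\,l!}
\big\|\partial_{r_1}^j\partial_{r_2}^lf|_{r=0}\big\|.$$
By the Leibniz rule, linear and multilinear inequalities remain true for
these norms. By the chain rule, so do (\ref{R}) for $j\le2$ and (\ref{psi}),
as long as $\|u\|_{H^s}\le\delta$. The identities below hold for each $r$. The
potential $V$, and hence the spaces $X$ and $X_*$, will not depend on $r$.

\medskip
We set
\begin{align*}
\M_0&=\|u_0\|_{H^s}+\|G_0\|_\infty+\nu^{-1}\|\beta_0\|_2,\\
\M&=\|u\|_{E^s}+\|G\|_{L^\infty L^\infty}+\nu^{-1}\|\beta_0\|_2,
\end{align*}
the last term being omitted in case (I). In the rest of this section $\M$ is
assumed to be small. Define $F=\int_0^xu^\circ+G$, so that $F'=u-\beta$, and
$$\phi=e^{iF},\qquad Y=\phi u_+,\qquad Z_h=\phi\psi_h,\qquad
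\sigma_h=C_-(u\psi_h)=C_-(\overline YZ_h).$$
Clearly $\|\phi\|_\infty\ls1$. From $\phi'=i(u-\beta)\phi$ and (\ref{mult1}) we
get $\|\phi'\|_{H^s}\ls\M(1+\|\phi'\|_{H^s})$. Hence
\begin{equation}\label{phi}
\|\phi\|_\infty\ls1,\qquad\|\phi'\|_{H^s}\ls\M.
\end{equation}

\begin{lemma}\label{gauge}
There is a potential $V$ as in Section \ref{sec-V} such that, for $h\in\S_\ka$,
\begin{equation}\label{Z}
(\L+\nu A)Z_h=2\phi\sigma_h'-2\beta Z_h'+e_h.
\end{equation}
Moreover,
\begin{gather}
\|e_h(t)\|_2+\|Z_h(t)\|_2\ls\ka^{-s}a_\ka(t),\qquad
\nu^{1/2}\|Z_h\|_{L^2H^{\alpha/2}}\ls\ka^{-s}c_\ka,\label{err}\\
\|\phi R_h\|_{L^\infty L^2}+\nu^{1/2}\|\phi R_h\|_{L^2H^{\alpha/2}}
\ls\M^2\ka^{-s-\eps},\label{phiR}
\end{gather}
where $a_\ka,c_\ka$ do not depend on $h$, and
$\|a\|_{L^1_t\ell^2}\ls T\M+\M^2$, $\|c\|_{\ell^2}\ls\M$.
\end{lemma}

\begin{proof}
We drop the index $h$. Let $W=F_t+\H F_{xx}+u^2+\nu AF$. By (\ref{eq}) and
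(\ref{G}),
$$(W^\circ)'=-\nu Bu^\circ,\qquad W-W^\circ=-\nu BG.$$
Put $V=W^\circ+\nu\partial_x^{-1}P_{>1}Bu^\circ$. Then $V'=-\nu P_1Bu^\circ$, so $V$
has the required properties, and $\|W-V\|_\infty\ls\M$.

Lemma \ref{calc} and the definition of $\mathcal P$ give
$$\psi_t-i\psi''=-2u\psi'-2u_-'\psi+2\sigma'-\nu\,d\psi[|D|^\alpha u].$$
Since $1-i\H=2C_-$, we also have
\begin{align*}
\bar\phi(\partial_t-i\partial_x^2)Z&=\psi_t-i\psi''+2(u-\beta)\psi'
+2(u-\beta)_-'\psi\\
&\quad+i\big((u-\beta)^2-u^2+W-\nu AF\big)\psi.
\end{align*}
Combining the two identities, we obtain (\ref{Z}) with
$$e=\big(i(W-V)-2\beta_-'-i\beta^2\big)Z-\nu\phi\,d\psi[Bu]-\nu\mathcal I,$$
where $\mathcal I=\phi\,d\psi[Au]+iZAF-AZ$. By the definition of $A$ we have
$\mathcal I=\int_{|y|\le1}\phi\,\mathcal I_y\,d\m$, with
$$\mathcal I_y=(e^{i\Delta_yF}-1-i\Delta_yF)\psi+(e^{i\Delta_yF}-1)\Delta_y\psi
+(\Delta_y\psi-d\psi[\Delta_yu]).$$

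Let $d_y=|y|\M+\|\Delta_yu\|_{H^s}$ and
$\mathcal D(t)=\nu\int_{|y|\le1}d_y^2\,d\m$. By (\ref{A}),
$\int_0^T\mathcal D\ls\M^2$. Separating $P_1$ from $P_{>1}$ shows that
$\|\Delta_yF\|_\infty\ls d_y$. We apply (\ref{psi}) to the first two terms of
$\mathcal I_y$, and Taylor's formula with (\ref{R}) to the third:
$$\ka^s\|\mathcal I_y\|_2\ls d_y^2|u|_\ka+d_y|\Delta_yu|_\ka+\ka^{-\eps}d_y^2.$$
The first estimate in (\ref{err}) thus holds with
$$a_\ka=(1+\mathcal D)|u|_\ka+\ka^{-\eps}\mathcal D
+\nu\int_{|y|\le1}d_y|\Delta_yu|_\ka\,d\m,$$
and Minkowski's inequality gives the bound on $\|a\|_{L^1_t\ell^2}$. The other
estimates follow from (\ref{A}), (\ref{R}), (\ref{psi}) and
$$\|\Delta_yZ\|_2\ls\ka^{-s}(d_y|u|_\ka+|\Delta_yu|_\ka),\qquad
\|\Delta_y(\phi R_h)\|_2\ls\M\ka^{-s-\eps}d_y.\qedhere$$
\end{proof}

\subsection{Estimate of the nonlinear term}
Let $p_\ka$ be a bump function at scale $\ka$, chosen as follows. For
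$\ka\ge64$ it equals $1$ on $[\ka/4,4\ka]$ and is supported in $[\ka/8,8\ka]$.
For $\ka<64$ it equals $1$ on $[-4\ka,4\ka]$ and is supported in
$[-8\ka,8\ka]$. Put $\Pi_\ka=p_\ka(D)$ and $z_\ka=\Pi_\ka Z_\ka$. For
$h\in\S_\ka$ put $Z_h^\flat=(1-\Pi_\ka)Z_h$.

In case (II) we have $\|\beta\|_\infty\ls\nu\M$ and $1-\alpha/2\le\alpha/2$.
Hence (\ref{err}) gives, in both cases,
\begin{equation}\label{beta}
\|\Pi_\ka(\beta Z_h')\|_{L^2}\ls\M(\nu\ka^\alpha)^{1/2}\ka^{-s}c_\ka.
\end{equation}

The following estimate is the core of the paper.

\begin{theorem}\label{thbil}
If $\M$ is small enough, then
$$\|z_\ka\|_X\ls\M\ka^{-s},\qquad
\|\Pi_\ka(\phi\sigma_\ka')\|_{X_*}\ls\M^2\ka^{-s-\theta},\qquad
\|u\|_\loc\ls\M.$$
\end{theorem}

\begin{proof}
Let $\omega(\ka,K)=\ka^{-s}(1+\ka/K)^{1/2}$. With suprema over $\ka$,
$h\in\S_\ka$ and the remaining dyadic index, define
\begin{gather*}
\mathcal X=\sup\ka^s\|P_\mu Z_h\|_X,\qquad
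\Sigma=\sup\frac{\|P_K\sigma_h\|_{L^2}}{\omega(\ka,K)},\\
\mathcal W=\sup_{K\ge2}K^{1/2+\eps}\|P_K^+(\phi u_-)\|_{L^2},\qquad
\N=\M+\mathcal X+\Sigma+\mathcal W.
\end{gather*}
Since $u$ is smooth, the functions $\psi_h$ are bounded in $H^2$ uniformly in
$\ka$ and $h$, because $L^j\psi_h=h(L)L^ju_+$. By (\ref{Z}), the functions
$\U^{-1}P_\mu Z_h$ are then uniformly Lipschitz in time. It follows that
$\mathcal X,\Sigma,\mathcal W$ are finite, depend continuously on the length of
the time interval, and tend to $0$ with it. We assume $\N\le1$ and prove that
$\N\ls\M+\N^2$. Recall that $\|Z_h\|_{L^\infty L^2}\ls\M\ka^{-s}$ and
$\|z_\ka\|_X\ls\N\ka^{-s}$.

\medskip\noindent{\it Step 1: frequency localization of $Z_h$.} We claim that
\begin{equation}\label{tail}
\|P_\mu Z_h^\flat\|_{L^2}\ls(\M+\Sigma)\,\ka^{-s}\mu^{-1/2}(\ka+\mu)^{-1/2}.
\end{equation}
Choose a bump function $q$ at scale $\ka+\mu$ which vanishes on $I_\ka$ and
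equals $1-p_\ka$ on the support of $\chi_\mu$. Write
$q(\xi)=\int e^{i\tau\xi}\tilde q(\tau)d\tau$ and $h_\tau(\xi)=e^{i\tau\xi}h(\xi)$.
We have $q(L)\psi_h=0$ and
$$(D\phi-\phi L)\psi_h=\phi(\sigma_h-\beta\psi_h).$$
Duhamel's formula for $e^{i\tau D}\phi-\phi e^{i\tau L}$ therefore gives
$$P_\mu Z_h^\flat=i\int\tilde q(\tau)\int_0^\tau e^{i(\tau-\tau')D}
P_\mu\big(\phi(\sigma_{h_{\tau'}}-\beta\psi_{h_{\tau'}})\big)\,d\tau'd\tau.$$
Here $h_{\tau'}\in C\langle\ka\tau'\rangle^{k+m+10}\S_\ka$. Note that
$\omega(\ka,K)\le\max(1,\mu/K)^{1/2}\omega(\ka,\mu)$. By (\ref{mult2}) and
(\ref{phi}), the $L^2$ norm of the inner integrand is
$$\ls\langle\ka\tau\rangle^{k+m+10}(\M+\Sigma)\,\omega(\ka,\mu).$$
The integrations in $\tau'$ and $\tau$ contribute $(\ka+\mu)^{-1}$, which proves
(\ref{tail}).

Write $Y=\sum_Nz_N+Y^\flat$, where $Y^\flat=\sum_NZ_N^\flat$. Summing
(\ref{tail}) and using Bernstein's inequality, we find
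\begin{equation}\label{Yflat}
\|P_\mu Y^\flat\|_{L^2}\ls\N\mu^{-1/2-\eps},\qquad
\|Y^\flat\|_{L^2}+\|Y^\flat\|_{L^2L^\infty}\ls\N.
\end{equation}

\medskip\noindent{\it Step 2: $\Sigma\ls\N^2$.} We estimate
$P_K(\overline YZ_h)$. By (\ref{Yflat}),
$\|\overline{Y^\flat}Z_h\|_{L^2}\ls\N^2\ka^{-s}$. Let $M=\ka+K$.

If $N\le2^{10}M$, only the frequencies $\ls M$ of $Z_h$ contribute to
$P_K(\bar z_NZ_h)$. This part of $Z_h$ has $X$ norm $\ls\N\ka^{-s}\log M$. By
(\ref{bil}), the sum over these $N$ is
$$\ls\N^2K^{-1/2+\theta}M^{1/2-\eps}\ka^{-s}\log M\ls\N^2\omega(\ka,K).$$
If $N>2^{10}M$, only the frequencies $\sim N$ of $Z_h^\flat$ contribute. By
Bernstein's inequality and (\ref{tail}),
$$\|P_K(\bar z_NZ_h)\|_{L^2}\ls\N^2K^{1/2}N^{1/2-\eps}\ka^{-s}N^{-1}.$$
The sum over these $N$ is $\ls\N^2\ka^{-s}$.

\medskip\noindent{\it Step 3: $\mathcal W\ls\M+\N^2$.} For $K\ge2$ let
$w_K=P_K^+\phi$. Since $D\phi=Y+\phi u_--\phi\beta$, we have
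$w_K=w_K^\sharp+w_K^\flat$, with
$$w_K^\sharp=D^{-1}P_K^+\sum_{N\sim K}z_N,\qquad
w_K^\flat=D^{-1}P_K^+(Y^\flat+\phi u_--\phi\beta).$$
By (\ref{Yflat}), (\ref{mult2}) and the definition of $\mathcal W$,
\begin{equation}\label{w}
\|w_K^\sharp\|_{X}+\|w_K^\sharp\|_{L^\infty L^2}\ls\N K^{-1/2-\eps},\qquad
\|w_K^\flat\|_{L^2}\ls\N K^{-3/2-\eps}.
\end{equation}
The terms $K\le4$ in $\mathcal W$ are $\ls\M$ by (\ref{mult1}). For $K\ge8$ we
use $u_-=\phi\overline Y$ to write
$$P_K^+(\phi u_-)=\sum_{K_1\ge K/2}P_K^+\Big(w_{K_1}^\flat u_-
+\phi\,w_{K_1}^\sharp\overline{Y^\flat}+\phi\sum_Nw_{K_1}^\sharp\bar z_N\Big).$$
In the first term only the frequencies $\ls K_1$ of $u_-$ matter. By
Bernstein's inequality its $L^2$ norm is
$\ls\N^2K^{1/2}K_1^{-3/2-\eps}K_1^{1/2-\eps}$. The second term is
$\ls\N^2K_1^{-1/2-\eps}$ by (\ref{Yflat}).

For the third term, (\ref{bil}) gives
$$\|P_J(w_{K_1}^\sharp\bar z_N)\|_{L^2}
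\ls\N^2J^{-1/2+\theta}K_1^{-1/2-\eps}N^{1/2-\eps}.$$
By (\ref{mult2}), the terms $N\le2^{10}K_1$ contribute
$\ls\N^2K^{-1/2+\theta}K_1^{-2\eps}$. If $N>2^{10}K_1$, then $J\sim N$, and these
terms contribute $\ls\N^2K_1^{-1/2-\eps}\sum_NN^{\theta-\eps}$. In each case the
sum over $K_1\ge K/2$ is $\ls\N^2K^{-1/2-\eps}$.

\medskip\noindent{\it Step 4: the term $\phi\sigma_h'$.} Let $K\ge2$,
$K\ge\ka/8$ and $J\le4K$. Then
$\|P_J\sigma_h'\|_{L^2}\ls\N\ka^{-s}(JK)^{1/2}$. By (\ref{bil}) and (\ref{w}), for
any $g\in X$,
$$\Big|\iint\bar g\,w_K^\sharp P_J\sigma_h'\Big|
\le\|\tilde P_J(\bar gw_K^\sharp)\|_{L^2}\|P_J\sigma_h'\|_{L^2}
\ls\N^2\ka^{-s}J^\theta K^{-\eps}\|g\|_X.$$
On the other hand,
$$\|w_K^\flat P_J\sigma_h'\|_{L^1L^2}
\ls\|w_K^\flat\|_{L^2}J^{1/2}\|P_J\sigma_h'\|_{L^2}\ls\N^2\ka^{-s}JK^{-1-\eps}.$$
Summing over all such $J$ and $K$, we obtain
\begin{equation}\label{key}
\sum_{K\ge\max(2,\ka/8)}\ \sum_{J\le4K}\|w_KP_J\sigma_h'\|_{X_*}
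\ls\N^2\ka^{-s-\theta}.
\end{equation}

Now fix $\mu$ and let $M=\ka+\mu$. Recall that $\sigma_h$ has only negative
frequencies. If $J>16M$, then only the blocks $w_K$ with $J/4\le K\le4J$
contribute to $P_\mu(\phi P_J\sigma_h')$, so (\ref{key}) applies. If $J\le16M$,
then $\|P_J\sigma_h'\|_{L^2}\ls\N^2\ka^{-s}(JM)^{1/2}$ by Step 2, and we use
(\ref{mult2}). This shows that $P_\mu(\phi\sigma_h')=f+g$, with
\begin{equation}\label{split}
\|f\|_{X_*}\ls\N^2\ka^{-s},\qquad\|g\|_{L^2}\ls\N^2\ka^{-s}(\mu M)^{1/2}.
\end{equation}
We also have
\begin{equation}\label{mainpart}
\|\Pi_\ka(\phi\sigma_h')\|_{X_*}\ls\N^2\ka^{-s-\theta}.
\end{equation}
For $\ka<64$ this follows from (\ref{split}). For $\ka\ge64$ the output
frequency is at least $\ka/8$. Thus only the terms appearing in (\ref{key})
contribute.

\medskip\noindent{\it Step 5: $\mathcal X\ls\M+\N^2$.} We apply $\Pi_\ka$, and
then $P_\mu(1-\Pi_\ka)$, to (\ref{Z}), and use Lemma \ref{lin}. In both cases
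$e_h$ and the commutator with $V$ are $O(\M\ka^{-s})$ in $L^1L^2$.

For $z=\Pi_\ka Z_h$ take $\Lambda=1+\nu\ka^\alpha$. By (\ref{err}) and (\ref{beta}),
$$\Lambda^{1/2}\|z\|_{L^2}+\Lambda^{-1/2}\big(\|\nu Az\|_{L^2}
+\|\Pi_\ka(\beta Z_h')\|_{L^2}\big)\ls\M\ka^{-s}.$$
The remaining term is estimated by (\ref{mainpart}).

For $z=P_\mu Z_h^\flat$ take $\Lambda=\mu(\ka+\mu)\ge\mu^2$. By Steps 1 and 2,
$$\Lambda^{1/2}\|z\|_{L^2}+\Lambda^{-1/2}\|\nu Az\|_{L^2}\ls(\M+\N^2)\ka^{-s}.$$
Also $\|P_\mu(\beta Z_h')\|_{L^2}\ls\mu\M\ka^{-s}\le\Lambda^{1/2}\M\ka^{-s}$. The
remaining term is estimated by (\ref{split}).

\medskip\noindent{\it Step 6: conclusion.} We have proved that
$\N\ls\M+\N^2$. A continuity argument in the length of the time interval
gives $\N\ls\M$, and the first two estimates follow.

For the third, fix a Schwartz function $g_0$ with frequencies in $[-1,1]$ and
with $|g_0|\ge1$ on $[0,1]$. Let
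$$g(t,x)=\exp\Big(i\int_0^tV(t',x_0)dt'\Big)g_0(x-x_0).$$
Since $|V'|\le1$, the function $\L g$ is bounded in $L^\infty L^2$, so
$\|g\|_X\ls1$. By (\ref{bil}), $\|\bar gz_N\|_{L^2}\ls\M N^{\theta-\eps}$. Summing
over $N$ and using (\ref{Yflat}), we get $\|Y\|_\loc\ls\M$. Since
$u=2\,{\rm Re}(\bar\phi Y)$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}
\subsection{Estimates for smooth solutions}\label{sec-apriori}
\begin{lemma}\label{local}
There are $\delta_0,T_0>0$ such that, if $\M_0\le\delta_0$ and $T\le T_0$, then
$\M+\|u\|_\loc\ls\M_0$.
\end{lemma}

\begin{proof}
By continuity in $T$ and Theorem \ref{thbil}, it is enough to prove, for
small $\M$, that
\begin{equation}\label{boot}
\M\ls\M_0+T^{1/2}\M+\M^{3/2}.
\end{equation}
We have
$$(\L+\nu A)z_\ka=2\Pi_\ka(\phi\sigma_\ka')-2\Pi_\ka(\beta Z_\ka')
+\Pi_\ka e_\ka+i[\Pi_\ka,V]Z_\ka.$$
Take the $L^2$ energy identity for each Taylor coefficient of $z_\ka$,
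multiply by $\ka^{2s}$ and sum. By Theorem \ref{thbil}, the first term on the
right contributes $\ls\M^3\sum\ka^{-\theta}$. By (\ref{beta}) and (\ref{err}),
the second contributes $\ls\M\sum c_\ka^2$. By (\ref{psi}) and (\ref{err}),
the last two contribute $\ls\M\|a\|_{L^1_t\ell^2}$. Hence
$$\sup_t\sum_\ka\ka^{2s}\|z_\ka(t)\|_2^2
+\nu\sum_\ka\ka^{2s+\alpha}\|z_\ka\|_{L^2}^2\ls\M_0^2+T\M^2+\M^3.$$
To return to $u$, we write
$$\phi P_\ka u_+=z_\ka-\Pi_\ka(\phi R_\ka)+(1-\Pi_\ka)(\phi P_\ka u_+).$$
The second term is controlled by (\ref{phiR}). In the third, $\phi$ may be
replaced by $P_{>1}\phi$, so its spatial $L^2$ norm is $\ls\M\|P_\ka u\|_2$.
Multiplying by $\bar\phi$, we see that $\|u\|_{E^s}$ is bounded by the
right-hand side of (\ref{boot}).

It remains to estimate $G$. First,
$\|P_{>1}G\|_\infty\ls\|u\|_{H^s}+\|\beta_0\|_2$. Next, the kernel of
$S_\alpha(t)P_1$ is $O(\langle x\rangle^{-1-\gamma})$ for some
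$\gamma=\gamma(\alpha)>0$, uniformly in $t,\nu\in[0,1]$. Thus (\ref{G}) gives
$$\|P_1G\|_{L^\infty L^\infty}\ls\|G_0\|_\infty+\|u\|_\loc^2\ls\M_0+\M^2.\qedhere$$
\end{proof}

The next lemma concerns a single solution, without parameter.

\begin{lemma}\label{mono}
If $\|u_0\|_{H^s}$ is small enough, then $\|u(t)\|_{H^s}\ls\|u_0\|_{H^s}$ as long
as the smooth solution exists.
\end{lemma}

\begin{proof}
Let $\mathcal E(u)=\sum_\ka\ka^{2s}\|\psi_\ka(u)\|_2^2$. By (\ref{R}), on a small
ball of $H^s$ we have $\mathcal E(u)\sim\|u\|_{H^s}^2$ and
$$d^2\mathcal E(u)[v,v]\ge(c-C\|u\|_{H^s})\|v\|_{H^s}^2\ge0.$$
So $\mathcal E$ is convex there. It is also translation invariant, hence
$$d\mathcal E(u)[u-\tau_yu]\ge\mathcal E(u)-\mathcal E(\tau_yu)=0.$$
By (\ref{levy}), $d\mathcal E(u)[|D|^\alpha u]\ge0$ if $\alpha>0$. For $\alpha=0$
we use $d\mathcal E(u)[u]\ge\mathcal E(u)$. Finally
$d\mathcal E(u)[\mathcal B(u)]=0$, by Lemma \ref{calc} and the antisymmetry of
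$\mathcal P$. Thus $\mathcal E(u(t))$ does not increase while $u$ stays in the
ball, and we conclude by continuity.
\end{proof}

\begin{proposition}\label{global}
Smooth solutions are global. Let $R,T>0$.
\begin{enumerate}
\item In case (I), if $\M_0\le R$, then $\|u\|_{E^s}+\|u\|_\loc\le C(R,T)$.
\item If $\alpha\ge1$ and $\nu>0$, then any smooth family with
$\|u_0\|_{H^s}\le R$ satisfies $\|u\|_{E^s}+\|u\|_\loc\le C(R,T,\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work on compact subintervals of the lifespan of $u^\circ$. For
$\lambda\le1$, the function $\lambda u(\lambda^2t,\lambda x)$ solves (\ref{eq})
with coefficient $\nu\lambda^{2-\alpha}\le1$. Its initial norm is at most
$\lambda^\eps\|u_0\|_{H^s}$, and $\|G_0\|_\infty$ is unchanged. By Lemma
\ref{mono}, we may therefore assume that $\|u^\circ(t)\|_{H^s}\le\delta_0/2$ for
all $t$.

We then apply Lemma \ref{local} on successive intervals of length $T_0$. At
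the beginning of each one we replace $r$ by $\rho r$. This multiplies the
Taylor coefficients of positive order by at most $\rho$, so a suitable
$\rho\le1$ restores the condition $\M_0\le\delta_0$. In the second case we use on
each interval the decomposition
$$\beta_0=P_1(u_0-u_0^\circ),\qquad G_0=\partial_x^{-1}P_{>1}(u_0-u_0^\circ).$$
The number of steps depends only on $R$ and $T$, so both bounds follow.

For a fixed $u_0$, the family $\tau_{r_2}u_0$ is of type (I), with
$G_0=\int_0^{r_2}\tau_yu_0\,dy$. Taking $m=3$, we bound the solution in
$H^{s+3}\subset H^2$ on bounded time intervals. Hence it is global.
\end{proof}

\subsection{Rough data}
Norms now have their usual meaning. Let $s>-1/2$ and $T>0$. Choose
$s_0\in(-1/2,\min(s,0))$ and an integer $m$ with $s_0+m>\max(s,2)$. Let $\Phi$
be the flow map for smooth data. For a smooth pair ${\bf v}=(u_0,v_0)$ put
$$\Phi_j({\bf v})=\partial_r^j\Phi(u_0+rv_0)|_{r=0}.$$
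We consider either $j=0$ and $v_0=0$, with constants independent of $\nu$, or
any $j\ge0$ with $\alpha\ge1$ and fixed $\nu>0$.

We claim that, on bounded sets of $H^{s_0}$,
\begin{gather}
\|\Phi_j({\bf v})\|_{E^{s_0+m}}\ls1+\|{\bf v}\|_{H^{s_0+m}},\label{tame}\\
\|\Phi_j({\bf v})-\Phi_j(\tilde{\bf v})\|_{E^{s_0}}
+\|\Phi_j({\bf v})-\Phi_j(\tilde{\bf v})\|_\loc
\ls\|{\bf v}-\tilde{\bf v}\|_{H^{s_0}},\label{lip}
\end{gather}
the latter when ${\bf v}-\tilde{\bf v}$ has no frequencies in $(-1,1)$.

For (\ref{tame}), apply Proposition \ref{global}, with $s_0$ in place of $s$
and $k=j$, to the family
$$\tau_{\rho r_2}(u_0+r_1v_0),\qquad\rho=(1+\|{\bf v}\|_{H^{s_0+m}})^{-1/m}.$$
Its hypothesis holds because $\rho^l\|{\bf v}\|_{H^{s_0+l}}\ls1$ for $l\le m$, by
interpolation. For (\ref{lip}), let $r_2$ move the pair in the direction of the
normalized difference, starting from any point of the segment
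$[{\bf v},\tilde{\bf v}]$, and integrate along this segment. The frequency
condition ensures that the primitive of this direction is bounded.

We conclude by the Bona-Smith argument \cite{BS}, written with frequency
envelopes as in \cite{Tao}. Let ${\bf v}\in H^s$, let
$0<\gamma<\min(s-s_0,s_0+m-s)$, and put
\begin{gather*}
\eta_N=N^{-\gamma}+\sum_K\min(K/N,N/K)^\gamma\|P_K{\bf v}\|_{H^s},\\
f_N=\Phi_j(P_{\le2N}{\bf v})-\Phi_j(P_{\le N}{\bf v}).
\end{gather*}
By (\ref{lip}) and (\ref{tame}),
$$\|f_N\|_{E^{s_0}}+\|f_N\|_\loc\ls N^{s_0-s}\eta_N,\qquad
\|f_N\|_{E^{s_0+m}}\ls N^{s_0+m-s}\eta_N.$$
Hence $\|P_Kf_N\|_{E^s}\ls\min(K/N,N/K)^\gamma\eta_N$, and Schur's test gives
\begin{equation}\label{BS}
\Big\|\sum_{N\ge N_0}f_N\Big\|_{E^s}^2\ls\sum_{N\ge N_0}\eta_N^2.
\end{equation}

Take $j=0$. Then $\Phi(P_{\le N}u_0)$ converges in $E^s$ and in the norm
$\|\cdot\|_\loc$. The limit $u$ is therefore a distributional solution. By
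(\ref{lip}), it is the smooth solution when $u_0$ is smooth. The convergence in
$\C([0,T];H^s)$ is uniform for $\nu\in[0,1]$ and $u_0$ in a compact subset of
$H^s$. For fixed $N$, the map $(u_0,\nu)\mapsto\Phi(P_{\le N}u_0)$ is continuous,
by (\ref{stab}), (\ref{tame}) and interpolation. This gives the continuous
extension. It inherits the semigroup property from smooth solutions.

Let $\alpha,\nu>0$. Since $u\in E^s$, we have $u(t_0)\in H^{s+\alpha/2}$ for almost
every $t_0$. Restarting at such times and iterating, we get
$u\in\C((0,T];H^\infty)$. If $\tilde u$ is another solution in the stated class,
then $\tilde u(t)=\Phi(\tilde u(t_0))(t-t_0)$ for $0<t_0<t$. Letting $t_0\to0$
gives $\tilde u=u$.

Finally, let $\alpha\ge1$ and $\nu>0$. By (\ref{tame}), (\ref{BS}) and homogeneity,
$$\|\Phi_j(u_0,v_0)\|_{L^\infty H^s}\ls\|v_0\|_{H^s}^j$$
for smooth $u_0,v_0$, with $u_0$ in a bounded set of $H^s$. By polarization, the
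$j$-th derivative of $\Phi$ at smooth points is a bounded $j$-linear map on
$H^s$. The bound of order $j+1$ shows that this derivative is Lipschitz on
bounded sets. All derivatives and Taylor's formula then extend by density, so
$\Phi$ is of class $\C^\infty$. \qed

\section{Ill-posedness results}\label{sec-ill}
We prove Theorem \ref{ill} by contradiction. If it fails, there is $\eta>0$
such that smooth solutions with $\nu=1$ satisfy
\begin{equation}\label{contra}
\|u_0\|_{H^s}\le\eta\quad\Longrightarrow\quad
\sup_{0\le t\le\eta}\|u(t)\|_{H^s}\le1/\eta.
\end{equation}

\subsection{The case $s<-1/2$}
Fix a real Schwartz function $f_0$ with $f_0(0)=-1$ and with Fourier support
away from the origin. Let $a=\eta N^{-s-1/2}/\|f_0'\|_{\dot H^s}$, so that
$a\to\infty$ as $N\to\infty$. The datum $u_0=aNf_0'(Nx)$ satisfies
$\|u_0\|_{H^s}\le\eta$. Write the solution as $u=aNv_N(aN^2t,Nx)$. Then
$$\partial_tv_N+(v_N^2)'=-a^{-1}\big(\H v_N''+N^{\alpha-2}|D|^\alpha v_N\big),
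\qquad\|v_N(t)\|_2\le\|f_0'\|_2.$$
By (\ref{contra}), $\int(N^{-2}+\xi^2)^s|\widehat{v_N}(t)|^2d\xi\ls1$ for
$t\le\eta aN^2$.

The functions $\partial_tv_N$ are bounded in $H^{-2}$. Along a subsequence,
$v_N(t)$ therefore converges weakly in $L^2$ to some $v(t)$, for every $t\ge0$.
We have
$$\sup_{t\ge0}\big(\|v(t)\|_2+\|v(t)\|_{\dot H^s}\big)<\infty.$$
For fixed $t$, the functions $f_0-\int_0^tv_N^2dt'$ are bounded in $L^1$, and
their derivatives converge to $v(t)$ in the sense of distributions. Hence
$v(t)=f'(t)$ for some continuous $f(t)\in L^1$. By weak lower semicontinuity,
\begin{equation}\label{HJ}
f(t)\le f_0-\int_0^tv^2\,dt'.
\end{equation}

Since $s<-1/2$, interpolation shows that $f(t)$ is bounded in $\dot H^\gamma$
for some $\gamma\in(0,1/2)$. So it is bounded in $L^p$ for some $p<\infty$,
uniformly in $t\ge0$. Thus there is $R>0$ such that, for every $t$, we have
$f(t)\ge-1/2$ at some point of $[0,R]$. But $f(t,0)\le-1$ by (\ref{HJ}). The
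Cauchy-Schwarz inequality gives $\int_0^Rv(t)^2dx\ge1/(4R)$. By (\ref{HJ})
again,
$$\int_0^Rf(t)\,dx\le\int_0^Rf_0\,dx-\frac t{4R}.$$
For large $t$ this contradicts the $L^p$ bound.

\subsection{The case $s=-1/2$, $\alpha<2$}
We use the following result of Gassot, G\'erard and Miller
\cite[Theorems 1.1 and 2.1]{GGM}, rewritten with our signs. Let $U$ solve
(\ref{eq}) with $\nu=0$ and real Schwartz datum $U_0$. Let $n$ be the number of
negative eigenvalues of $L_{U_0}$. Then there are $U_\infty\in H^1$ and
$p_1,\dots,p_n\in\mathbb C$, with distinct positive imaginary parts, such that
\begin{equation}\label{sol}
U(t,x)+\sum_{j=1}^n\frac{2\,{\rm Im}\,p_j}{|x+t/{\rm Im}\,p_j+p_j|^2}
-e^{-t\H\partial_x^2}U_\infty\longrightarrow0
\end{equation}
in $H^1$ as $t\to+\infty$.

Define $g\in L^2_+$ by $\hat g(\xi)=(1+\xi)^{-1}{\bf 1}_{[0,\Lambda]}(\xi)$, with
$\Lambda$ large. Then $\langle Dg,g\rangle\ls\log\Lambda$. On the other hand, the
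Fourier transform of $|g|^2$ is $\gtrsim\xi^{-1}\log\xi$ on $[2,\Lambda/2]$. Hence
$\||g|^2\|_{\dot H^{1/2}}\gtrsim(\log\Lambda)^{3/2}$. By duality, for large
$\Lambda$ there is a real Schwartz function $U_0$ such that
$$\|U_0\|_{\dot H^{-1/2}}\le\eta,\qquad
\langle L_{U_0}g,g\rangle=\langle Dg,g\rangle+\int U_0|g|^2<0.$$
The essential spectrum of $L_{U_0}$ is $[0,\infty)$, so $n\ge1$.

By (\ref{sol}), suitable translates of $U(t)$ converge weakly in $L^2$ to a
soliton profile. Its Fourier transform has modulus
$2\pi e^{-|\xi|{\rm Im}\,p_1}$, so it does not belong to $\dot H^{-1/2}$. By weak
lower semicontinuity, there are $\rho,t_1>0$ such that
$$\|(\rho^2+D^2)^{-1/4}U(t_1)\|_2>2/\eta.$$

Now take $u_0=NU_0(Nx)$, so that $\|u_0\|_{H^{-1/2}}\le\eta$. The solution is
$u=NU_N(N^2t,Nx)$, where $U_N$ solves (\ref{eq}) with datum $U_0$ and
$\nu=N^{\alpha-2}\to0$. By (\ref{stab}), $U_N(t_1)\to U(t_1)$ in $L^2$. For large
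$N$ we obtain
$$\|u(t_1/N^2)\|_{H^{-1/2}}=\|(N^{-2}+D^2)^{-1/4}U_N(t_1)\|_2>1/\eta.$$
This contradicts (\ref{contra}) and completes the proof of Theorem \ref{ill}.
\qed

\appendix
\section{Appendix}
The last case does not involve dispersion. The argument is the classical
parabolic one; see \cite{Bek,Dix} for the Burgers equation.

\begin{theorem}\label{endpoint}
Let $\alpha=2$, $\nu=1$ and $u_0\in H^{-1/2}(\R)$. For every $T>0$, (\ref{dBO})
has a unique solution in $\C([0,T];H^{-1/2})\cap L^4([0,T];L^2)$, and it depends
smoothly on $u_0$.
\end{theorem}

\begin{proof}
Let first $T\le1$. By Plancherel's theorem and Minkowski's inequality,
$$\|S_2(t)u_0\|_{L^4L^2}^2\ls\int\|e^{-2t\xi^2}\|_{L^2(0,T)}|\hat u_0|^2d\xi
\ls\|u_0\|_{H^{-1/2}}^2.$$
The left-hand side tends to $0$ with $T$. Let
$\mathcal Jf=\int_0^tS_2(t-t')\partial_xf(t')dt'$. We have
$\|\partial_xS_2(t)f\|_2\ls t^{-3/4}\|f\|_1$. The Hardy-Littlewood-Sobolev
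inequality then gives $\|\mathcal Jf\|_{L^4L^2}\ls\|f\|_{L^2L^1}$. Moreover,
$$\|\mathcal Jf(t)\|_{H^{-1/2}}^2
\ls\int|\xi|\Big(\int_0^te^{-\tau\xi^2}\|f(t-\tau)\|_1d\tau\Big)^2d\xi
\ls\|f\|_{L^2L^1}^2,$$
because the Laplace transform is bounded on $L^2(0,\infty)$. Continuity in time
follows by density.

Since $\|uv\|_{L^2L^1}\le\|u\|_{L^4L^2}\|v\|_{L^4L^2}$, the contraction principle
gives a unique local solution, depending smoothly on the data near $u_0$. This
solution belongs to $L^2$ at almost every time, so Theorem \ref{main} extends
it globally. On $[0,T]$ its orbit is compact in $H^{-1/2}$, and finitely many
local steps give smooth dependence.
\end{proof}

\end{document}
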